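\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sine}{\mathsf{Sine}_\beta}
\newcommand{\Bead}{\mathsf{Bead}_{\beta,h}}

\title{\large\bf BULK UNIVERSALITY FOR THE $\beta$-CORNERS PROCESS\\ WITH AN ARBITRARY TOP ROW}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $\beta$-corners process extends to all $\beta>0$ the law of the eigenvalues of the nested corners of a randomly rotated matrix with prescribed spectrum. Its local bulk statistics have been identified for $\beta=2$, for $\beta=\infty$, and for special random top rows. We prove bulk universality for every $\beta>0$ and arbitrary deterministic top rows with a limiting profile. At any fixed level and fixed energy in the liquid region, consecutive rows converge to the bead process of Najnudel and Vir\'ag, whose rows are $\Sine$. Any diverging number of steps away from the top row suffices. The proof compares the given array with a consistent Hua--Pickrell array, of the kind used by Assiotis, Gunes and Soor. Finally, we show that the bead chain converges to $\Sine$ from every balanced initial configuration of density one, which gives uniqueness of its invariant law.
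\end{abstract}

\section{Introduction}

Let $\beta>0$ and let $y=(y_1\le\dots\le y_N)$ be a finite sequence of real numbers, which we call a \emph{row}. Take independent Gamma variables $\gamma_j$ with shape $\beta/2$ and mean one, and let $x$ be the row of the $N-1$ zeros of the polynomial
\begin{equation}\label{step}
\prod_{j=1}^N(z-y_j)\sum_{j=1}^N\frac{\gamma_j}{y_j-z}.
\end{equation}
The row $x$ interlaces with $y$. If the $y_j$ are distinct, it has the Dixon--Anderson density, proportional to $\prod_{i<j}(x_j-x_i)\prod_{i,j}|x_i-y_j|^{\beta/2-1}$; see \cite{AN}. Iterating with fresh weights gives rows $x(0)=y,\,x(1),\,x(2),\dots$. This array is the \emph{$\beta$-corners process}, or orbital beta process, with top row $y$. For $\beta=1,2,4$, the row $x(t)$ is the spectrum of the $(N-t)\times(N-t)$ corner of $U\operatorname{diag}(y)U^*$, where $U$ is Haar orthogonal, unitary or symplectic.

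The bulk universality problem asks whether the local statistics of this array forget the top row. For $\beta=2$ the array is determinantal, and Metcalfe \cite{Met} obtained the sine process by steepest descent. Gorin and Kleptsyn \cite{GK} found the bulk limit at $\beta=\infty$. For finite general $\beta$, Najnudel and Vir\'ag \cite{NV1} constructed the expected limit, which extends Boutillier's bead process \cite{Bout}. They proved convergence to it when the top row is a Gaussian $\beta$-ensemble, and Huang \cite{Hu} obtained the same limit for minors of Wigner matrices. For a prescribed top row and general $\beta$, other regimes are understood; see \cite{Cu} for the bottom rows and \cite{GH} for global fluctuations.

To our knowledge, the bulk problem for a general prescribed top row has remained open for all finite $\beta$ outside the classical values. A row of the array is then not a log-gas in an external potential. So neither the universality theory of $\beta$-ensembles \cite{BEY}, nor the recent characterisations of $\Sine$ by loop equations (for rational $\beta$) \cite{BH} and by DLR equations \cite{A}, applies directly. In this paper we solve the problem for all $\beta>0$.

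We first describe the limit. Call a strictly increasing sequence $(x_j)_{j\in\mathbb Z}$ \emph{admissible} if $x_j/j\to1$ as $|j|\to\infty$ and $\sum_{1\le|x_j|\le R}x_j^{-1}$ converges as $R\to\infty$. Write $\operatorname{pv}\sum=\lim_{R\to\infty}\sum_{|x_j|\le R}$. For $h\in\mathbb R$, one step of the \emph{bead chain} replaces $x$ by the zeros of
\[
h+\operatorname{pv}\sum_j\frac{\gamma_j}{x_j-z}.
\]
The sum converges almost surely and there is one zero in each gap of $x$, so the new sequence is again admissible. We normalise the $\Sine$ process \cite{KS,VV} to have intensity one. It is almost surely admissible and is invariant for the chain \cite{NV1}. We write $\Bead$ for the law of the chain started from $\Sine$.

Rows are identified with their counting measures. Convergence of a sequence of rows means joint convergence in law of finitely many of them, for the vague topology. Let $\HH$ be the open upper half-plane. Our main result is the following.

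\begin{thm}\label{main}
Let $\beta>0$ and let $t_n\to\infty$ be integers. Let $y^{(n)}$ be deterministic rows with at least $(1+c)t_n$ points, for some fixed $c>0$. Suppose that
\[
\sum_j\frac1{y^{(n)}_j-t_nz}\longrightarrow m(z),\qquad z\in\HH,
\]
where $m(z)\not\equiv-1/z$. Suppose also that $\omega+1/m(\omega)=0$ for some $\omega\in\HH$, and write $m(\omega)=\rho(h+\ii\pi)$ with $\rho>0$ and $h\in\mathbb R$. Then the $\beta$-corners process with top row $y^{(n)}$ satisfies
\[
\big(\rho\,x(t_n+r)\big)_{r\ge0}\longrightarrow\Bead .
\]
In particular, $\rho\,x(t_n)$ converges to $\Sine$.
\end{thm}

\begin{cor}\label{macro}
Let $\beta>0$. Let the top row have $N$ points, with empirical measure converging weakly to a probability measure $\mu$, and put $m_\mu(z)=\int(y-z)^{-1}\mu(dy)$. Let $k_N/N\to\alpha\in(0,1)$ and $E_N\to E$. Suppose that $(\alpha,E)$ lies in the liquid region, meaning that
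\[
w+\frac{1-\alpha}{m_\mu(w)}=E\quad\text{for some }w\in\HH .
\]
Write $m_\mu(w)=\rho(h+\ii\pi)$. Then the rows with $k_N,k_N-1,k_N-2,\dots$ points, rescaled by $x\mapsto N\rho(x-E_N)$, converge to $\Bead$.
\end{cor}

\begin{proof}
The step \eqref{step} commutes with affine maps. Apply Theorem \ref{main} to the row $N(y-E_N)$ with $t_N=N-k_N$. Then $m(z)=m_\mu(E+(1-\alpha)z)$ and $\omega=(w-E)/(1-\alpha)$. Since $zm(z)\to-1/(1-\alpha)$ along the imaginary axis, $m$ is not $-1/z$.
\end{proof}

\begin{rmk}
The point $w$ is the value at $E$ of the subordination function for the free compression of $\mu$, and $\rho/\alpha$ is the limiting density of row $k_N$ at $E$. No regularity of $\mu$, moment condition or rate of convergence is needed. There is no averaging over the energy or the level.
\end{rmk}

\begin{rmk}
By conditioning, both statements hold for random top rows satisfying the hypotheses in probability. They therefore cover any consistent random interlacing array, in the sense of \cite{AN,AGS}, whose rows have a deterministic limit profile. We prove convergence in law only. We do not treat spectral edges or rates of convergence.
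\end{rmk}

We now outline the proof. Assiotis, Gunes and Soor \cite{AGS} study joint moments of characteristic polynomials through two facts. The row average of a consistent array is a backward martingale, because it is the mean of the exchangeable diagonal entries. Moreover, the Hua--Pickrell measures form such an array. We use the second fact for a local question.

We drive two arrays with the same weights and take an average of their difference against a Poisson kernel. If the pole of the kernel moves along a suitable straight line, this average is almost a martingale, while the corresponding variance decays. The two arrays therefore become locally equal up to a translation. Affine images of the Hua--Pickrell array realise every pair $(\rho,h)$, and their rows are exactly circular $\beta$-ensembles, so they identify the limit. The unknown translation is removed by the tail triviality of $\Sine$, due to Assiotis and Suzuki \cite{AS}.

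Several tools are adapted from work on Dyson Brownian motion. Following Stieltjes transforms along characteristics is as in Huang and Landon \cite{HL}. Comparison through a common noise comes from \cite{BEYY,LSY}, and the Stieltjes transform weighted by the displacement is Bourgade's observable \cite{Bou}.

Finally, in Section \ref{secbead} we apply Theorem \ref{main} to the long-time behaviour of the bead chain; see Theorem \ref{ergodic}.

\section{Preliminaries}

We use the following known results. Let $\mathfrak m_n$ be the Hua--Pickrell measure with parameter zero, that is, the law on rows of $n$ points with density proportional to
\[
\prod_j(1+x_j^2)^{-\beta(n-1)/2-1}\prod_{i<j}|x_i-x_j|^\beta .
\]
Under $x=\cot(\theta/2)$ it is the circular $\beta$-ensemble $\mathsf C\beta\mathsf E_n$.

\begin{prop}[\cite{Ner}; see \cite{AGS}, Section 3.2]\label{HP}
The step \eqref{step} takes $\mathfrak m_n$ to $\mathfrak m_{n-1}$.
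\end{prop}

\begin{prop}\label{known}
Let $\beta>0$. For an arc $I$, let $D(I)$ be the number of points of $\mathsf C\beta\mathsf E_n$ in $I$ minus its mean $n|I|/2\pi$.
\begin{enumerate}
\item[(i)] \cite{KS} The angles in $(-\pi,\pi]$, multiplied by $n/2\pi$, converge in law to $\Sine$.
\item[(ii)] \cite{NV2} $\E D(I)^2\le C_\beta\log(2+n|I|)$.
\item[(iii)] \cite{CMN} $\sup_I|D(I)|\le(\log n)^2$ with probability tending to one.
\item[(iv)] \cite{AS} $\Sine$ has trivial tail $\sigma$-algebra.
\end{enumerate}
\end{prop}

Rows will be labelled by intervals of integers, so that $x_j(t)\le x_j(t+1)\le x_{j+1}(t)$. The step from $x(t)$ to $x(t+1)$ uses weights $\gamma_j(t)$ taken from one i.i.d.\ family indexed by $j\in\mathbb Z$ and $t\ge0$. Set
\[
s_t(z)=\sum_j\frac1{x_j(t)-z},\qquad G_t(z)=\sum_j\frac{\gamma_j(t)}{x_j(t)-z},\qquad \xi_t=G_t-s_t .
\]
For $\eta=\Im z>0$ and $p\ge2$ we have
\begin{equation}\label{ward}
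\sum_j|x_j(t)-z|^{-p}\le\eta^{1-p}\,\Im s_t(z),
\end{equation}
with equality for $p=2$. In the same way $|G_t'|\le\Im G_t/\eta$. Taking the logarithmic derivative of \eqref{step} gives
\begin{equation}\label{rec}
s_{t+1}=s_t-G_t'/G_t,\qquad\text{and hence}\qquad|s_{t+1}(z)-s_t(z)|\le1/\eta .
\end{equation}

\begin{lem}\label{cont}
Let $x$ be admissible and let $s(z)=h+\operatorname{pv}\sum_j(x_j-z)^{-1}$.
\begin{enumerate}
\item[(i)] $s(\ii K)\to h+\ii\pi$ as $K\to\infty$.
\item[(ii)] If the Stieltjes transforms of finite rows $y^{(n)}$ converge to $s$ on $\HH$, then the corners processes with top rows $y^{(n)}$ converge to the bead chain started from $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The imaginary part is a Riemann sum. The real part of the sum is $\operatorname{pv}\sum x_j^{-1}\cdot x_j^2/(x_j^2+K^2)$, which tends to zero by Abel summation.

(ii) The rows converge vaguely, so we may label them with $y_j^{(n)}\to x_j$ and use the same weights. By the equality case of \eqref{ward}, the sequences $((y^{(n)}_j-z)^{-1})_j$ converge in $\ell^2$. Hence $G^{(n)}_0$ converges in probability to $G=h+\operatorname{pv}\sum\gamma_j/(x_j-z)$. The convergence is locally uniform, since maps of $\HH$ into itself form a normal family.

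By \eqref{rec}, the Stieltjes transform of the next row converges to $s-G'/G$. This function has residue $-1$ at each zero of $G$, has no other poles, and tends to $h+\ii\pi$ along the imaginary axis. By (i) and the Nevanlinna representation, it equals $h+\operatorname{pv}\sum(x_j'-z)^{-1}$, where $x'$ is the new row. Now iterate.
\end{proof}

From now on $L\to\infty$ is a large parameter. We write $X\prec Y$, or $X=O_\prec(Y)$, if for all $\varepsilon,K>0$ we have $\mathbb P(|X|>L^\varepsilon Y)\le L^{-K}$ for large $L$, uniformly in all other parameters. An event holds \emph{with high probability} if it fails with probability $O(L^{-K})$ for every $K$. Both notions survive unions over polynomially many events.

We have $\E e^{u(\gamma-1)}\le e^{Cu^2}$ for small $|u|$. The exponential supermartingale then gives, for coefficients $\kappa_j(t)$ determined by the rows up to time $t$,
\begin{equation}\label{conc}
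\sum_{t,j}|\kappa_j(t)|^2\le B^2\quad\Longrightarrow\quad\sum_{t,j}(\gamma_j(t)-1)\kappa_j(t)\prec B .
\end{equation}
For a single time step, $B$ may depend on the current row. In particular $\sum_j\gamma_j|\kappa_j|\prec\sum_j|\kappa_j|$, however long the row is.

\begin{defn}
Let $\sigma=\sigma_L$ satisfy $\Im\sigma=\pi$ and $\sigma\to h+\ii\pi$. A sequence of rows $y=y^{(L)}$ with distinct points is \emph{regular} if, for some $\varepsilon_L\downarrow0$, its Stieltjes transform satisfies
\begin{equation}\label{reg}
|s(z)-\sigma|\le\frac{L^{\varepsilon_L}}{\Im z}\qquad\text{for }|\Re z|\le L,\quad L^{\varepsilon_L}\le\Im z\le L .
\end{equation}
\end{defn}

A limit statement valid for all regular sequences automatically holds uniformly over the rows satisfying \eqref{reg} with a given $\varepsilon_L$.

\begin{lem}\label{rigid}
Let $y$ be regular. Then \eqref{reg} is preserved, with a new $\varepsilon_L$, if every point is moved by at most $L^{o(1)}$. Moreover, $y$ can be labelled so that
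\begin{equation}\label{label}
|y_j-j|\le L^{o(1)}\qquad\text{for }|j|\le L/2 .
\end{equation}
\end{lem}

\begin{proof}
In the region of \eqref{reg} we have $\Im s\le C$. If the points move by at most $d$ and $\Im z\ge2d$, then by \eqref{ward} $s(z)$ changes by at most $Cd/\Im z$. This proves the first claim.

Put $\eta=L^{\varepsilon_L}$ and let $I\subset[-L,L]$ be an interval. Deforming $I+\ii\eta$ to the other three sides of the rectangle that reaches height $L$ gives
\[
\frac1\pi\int_I\Im s(e+\ii\eta)\,de=|I|+O(\eta\log L).
\]
The left side is $\sum_j\chi(y_j)$, where $\chi$ is the Poisson extension of $\mathbf 1_I$ to height $\eta$. We have $|\chi-\mathbf 1_I|\le C\eta/(\eta+\operatorname{dist}(\cdot,\partial I))$, and $\chi(y)\le C\eta L/y^2$ for $|y|\ge2L$. Since $\Im s\le C$, there are $O(r)$ points within distance $r$ of $\partial I$ for $\eta\le r\le3L$, and $\sum_{|y_j|\ge2L}y_j^{-2}=O(1/L)$. So $I$ contains $|I|+O(\eta\log L)$ points, which gives \eqref{label}.
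\end{proof}

Regular rows will always carry a labelling satisfying \eqref{label}. The labels can still be shifted by any integer of size $L^{o(1)}$.

\section{A comparison result for rows of interlacing arrays}

\subsection{Transport along characteristics}

For $\sigma\in\HH$ put $a=\Im(-1/\sigma)=\Im\sigma/|\sigma|^2$. A \emph{characteristic} is a sequence $z_t=z_0+t/\sigma$. Its height is $\eta_t=\eta_0-at$.

\begin{lem}\label{locallaw}
Let $\sigma$ range over a compact subset of $\HH$ and fix $\varepsilon>0$. Suppose that $\eta_0\le L^3$ and $|s_0(z_0)-\sigma|\le L^{o(1)}/\eta_0$. Then $s_t(z_t)-\sigma\prec1/\eta_t$ for all rows $t$ with $\eta_t\ge L^\varepsilon$.
\end{lem}

\begin{proof}
Let $e_t=s_t(z_t)-\sigma$ and $\lambda=L^{\varepsilon'}$, where $\varepsilon'<\varepsilon/10$ is arbitrarily small. Stop the process at the first time that $|e_t|>\lambda^4/\eta_t$. Consider an earlier time $t$, write $\eta=\eta_t$, and evaluate all functions at $z_{t+1}$.

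By \eqref{ward} we have $|s_t'|\le C/\eta$ and $s_t=\sigma+e_t+s_t'/\sigma+O(\eta^{-2})$. By \eqref{conc}, with high probability $|\xi_t|\le\lambda\eta^{-1/2}$ and $|\xi_t'|\le\lambda\eta^{-3/2}$. Thus $G_t-\sigma=e_t+\xi_t+O(1/\eta)=O(\lambda\eta^{-1/2})$. Expanding $1/G_t$ around $1/\sigma$ in \eqref{rec} gives
\[
e_{t+1}=e_t+\frac{s_t'}{\sigma^2}e_t+\Big(\frac{s_t'\xi_t}{\sigma^2}-\frac{\xi_t'}{\sigma}\Big)+O(\lambda^2\eta^{-2}).
\]
The bracket has the form $\sum_j(\gamma_j-1)\kappa_j$ with $\sum_j|\kappa_j|^2\le C\eta^{-3}$. By \eqref{conc}, the sum of the brackets over times before $t$ is at most $\lambda/\eta_t$ with high probability. Also $|s_t'|\le(\Im\sigma+|e_t|+C/\eta)/\eta$, so
\[
|s_t'e_t/\sigma^2|\le a|e_t|/\eta+O(\eta^{-2}).
\]
Up to and including the stopping time, we therefore have
\[
|e_t|\le\frac{C\lambda^2}{\eta_t}+\sum_{r<t}\frac a{\eta_r}|e_r| .
\]
Since $1+a/\eta_r=\eta_{r-1}/\eta_r$, the discrete Gronwall inequality yields
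\[
|e_t|\le\frac{C\lambda^2}{\eta_t}+\sum_{r<t}\frac{C\lambda^2}{\eta_r}\cdot\frac a{\eta_{t-1}}\le\frac{C\lambda^2\log L}{\eta_t}.
\]
This is smaller than $\lambda^4/\eta_t$. So with high probability the process is not stopped.
\end{proof}

For the rest of this section we fix
\[
T=\lfloor L^{1/10}\rfloor,\qquad\ell=T^{1/50},\qquad z_t=\ii\ell-\frac{T-t}{\sigma},\qquad\eta_t=\Im z_t .
\]
Thus $z_T=\ii\ell$ and $\eta_0\asymp|z_0|\asymp T$. If the top row is regular, then Lemma \ref{locallaw} and \eqref{conc} give
\begin{equation}\label{LL}
s_t(z)-\sigma\prec(\Im z)^{-1},\qquad G_t(z)-\sigma\prec(\Im z)^{-1/2}
\end{equation}
for $t\le2T$, $|z|\le L/2$ and $\Im z\ge\ell/2$. We define the \emph{phase} of a labelled regular row by
\[
\varphi(y)=\sum_{|j|\le L/5}\pi_j\,(y_j-j),\qquad\pi_j=\frac{\eta_0}{\pi|j-z_0|^2}.
\]
Here $\sum_{|j|\le L/5}\pi_j=1+O(T/L)$ and $\sum_j|\pi_{j+1}-\pi_j|=O(1/T)$. Summation by parts then shows that, for integers $|k|\le L^{o(1)}$,
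\begin{equation}\label{relabel}
\varphi\big((y_{j+k})_j\big)=\varphi(y)+k+o(1).
\end{equation}

\subsection{An approximate martingale}

Consider one step $x\mapsto x'$ with fixed weights, where $x$ has distinct points, and let $W=\sum_j\gamma_j$. The zeros $x_i'$ of $G$ are simple, and
\begin{equation}\label{R}
-\frac1{G(z)}=\frac zW+\mathrm{const}+\sum_i\frac{r_i}{x_i'-z},\qquad r_i=\frac1{G'(x_i')}>0,
\end{equation}
with a real constant. Differentiating $G(x_i')=0$ shows that the Jacobian of the step is
\[
A_{ij}=\frac{\partial x_i'}{\partial x_j}=\frac{r_i\gamma_j}{(x_j-x_i')^2}>0,\qquad\text{with}\quad\sum_jA_{ij}=1 .
\]
Next differentiate the logarithm of $\prod_i(z-x_i')=-W^{-1}G(z)\prod_j(z-x_j)$ with respect to $x$, in the direction of a real vector $w$. This gives
\begin{equation}\label{key}
\sum_i\frac{(Aw)_i}{x_i'-z}=\sum_j\frac{w_j}{x_j-z}-\frac1{G(z)}\sum_j\frac{\gamma_jw_j}{(x_j-z)^2}.
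\end{equation}
Take $w=x$, so that $Aw=x'$, and let $z\to\infty$. Then \eqref{key} says that the diagonal entry $\sum x_j-\sum x_i'$ equals $\sum\gamma_jx_j/W$. Its conditional mean is the row average, which is the backward martingale property used in \cite{AGS}. We now use \eqref{key} along the characteristic $z_t$ instead.

\begin{prop}\label{homog}
Let $y$ and $\tilde y$ be regular rows with the same labels. Suppose that $\max_j|y_j-\tilde y_j|\le L^{o(1)}$ and that $y_j=\tilde y_j$ for $|j|>L/3$. Run both arrays with the same weights. Then $\max_j|\tilde x_j(t)-x_j(t)|\le L^{o(1)}$ for all $t$. Moreover, for $t=T+r$ with $r\ge0$ fixed,
\[
\max_{j:\,|x_j(t)|\le\ell}\big|\tilde x_j(t)-x_j(t)-\varphi(\tilde y)+\varphi(y)\big|\longrightarrow0\quad\text{in probability.}
\]
\end{prop}

\begin{proof}
For $u\in[0,1]$, let $x(t;u)$ be the array with top row $(1-u)y+u\tilde y$ and the same weights. These top rows are regular, uniformly in $u$, by Lemma \ref{rigid}. The velocity $\delta(t)=\partial_ux(t;u)$ satisfies $\delta(t+1)=A\delta(t)$. Since $A$ is stochastic, $\|\delta(t)\|_\infty\le\|\tilde y-y\|_\infty$, which proves the first claim.

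Fix $u$; all estimates below are uniform in it. Define the local mean and variance
\[
p_j=\frac{\eta_t}{|x_j(t)-z_t|^2},\qquad c_t=\frac{\sum_jp_j\delta_j(t)}{\sum_jp_j},\qquad U_t=\sum_jp_j(\delta_j(t)-c_t)^2 .
\]
Note that $p_j\le1/\eta_t$, and that $\sum_jp_j=\Im s_t(z_t)=\pi+O_\prec(1/\eta_t)$ by \eqref{LL}.

Consider the step from time $t<T+r$, and use primes for quantities at time $t+1$. Put $z=z_{t+1}$, $\eta=\eta_{t+1}$, $v=\delta(t)-c_t$ and $v'=Av=\delta(t+1)-c_t$.

\emph{Step 1: the local mean.} Since $z=z_t+1/\sigma$, we have
\[
\frac1{x_j-z}=\frac1{x_j-z_t}+\frac{1+O(1/\eta)}{\sigma(x_j-z)^2}.
\]
Also $1/G_t(z)=1/\sigma+O_\prec(\eta^{-1/2})$ and $|x_j-z|^{-2}\le Cp_j/\eta$. For $w$ determined at time $t$, the imaginary part of \eqref{key} therefore reads
\begin{equation}\label{mart}
\sum_ip_i'(Aw)_i=\sum_jp_jw_j+M[w]+O_\prec\Big(\eta^{-3/2}\sum_jp_j|w_j|\Big),
\end{equation}
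where
\[
M[w]=\Im\sum_j\frac{(1-\gamma_j)w_j}{\sigma(x_j-z)^2}
\]
has conditional mean zero.

Take $w=v$. Then $\sum p_jv_j=0$, $\sum p_j|v_j|\prec U_t^{1/2}$ and $\sum p_j^2v_j^2\le U_t/\eta$. By \eqref{conc} we have $M[v]\prec\eta^{-3/2}U_t^{1/2}$, and so
\begin{equation}\label{mean}
c_{t+1}-c_t\prec\eta^{-3/2}U_t^{1/2}.
\end{equation}

\emph{Step 2: the local variance.} We have $U_{t+1}\le\sum_ip_i'(v_i')^2$ and
\[
(v_i')^2=(Av^2)_i-\sum_jA_{ij}(v_j-v_i')^2 .
\]
Taking $w=v^2$ in \eqref{mart} gives
\begin{equation}\label{var}
U_{t+1}\le U_t+M[v^2]+O_\prec(\eta^{-3/2}U_t)-\mathcal D,\qquad\mathcal D=\sum_{i,j}p_i'A_{ij}(v_j-v_i')^2 .
\end{equation}
Now $|x_j-x_i'|\le|x_j-z|+|x_i'-z|\le2|x_j-z||x_i'-z|/\eta$. Inserting this in $A_{ij}$ separates the two sums:
\begin{equation}\label{sep}
\mathcal D\ge\frac{1-O(1/\eta)}4\Big(\sum_i\frac{\eta^2r_i}{|x_i'-z|^4}\Big)\min_{b\in\mathbb R}\sum_j\gamma_jp_j(v_j-b)^2 .
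\end{equation}
To bound the first factor, put $R=-1/G_t$ and $z^*=z+\ii\eta$, so that $|x_i'-z^*|^2=|x_i'-z|^2+3\eta^2$. By \eqref{R} and \eqref{LL}, with high probability
\[
3\sum_i\frac{\eta^2r_i}{|x_i'-z|^4}\ge\sum_i\Big(\frac{r_i}{|x_i'-z|^2}-\frac{r_i}{|x_i'-z^*|^2}\Big)=\frac{\Im R(z)}\eta-\frac{\Im R(z^*)}{2\eta}=\frac{a+o(1)}{2\eta}.
\]
The minimum in \eqref{sep} equals
\[
\sum_j\gamma_jp_jv_j^2-\frac{\big(\sum_j(\gamma_j-1)p_jv_j\big)^2}{\Im G_t(z_t)}=\sum_j\gamma_jp_jv_j^2-O_\prec(U_t/\eta).
\]
Hence, with high probability,
\[
\mathcal D\ge\frac a{25\eta}\sum_j\gamma_jp_jv_j^2-O_\prec(U_t/\eta^2).
\]

We now take expectations in \eqref{var}. By \eqref{rec} and the bound on $\|\delta\|_\infty$, the variables $U_t$, $U_{t+1}$, $M[v^2]$ and $\sum\gamma_jp_jv_j^2$ have second moments bounded by a fixed power of $L$. So the exceptional events contribute $O(L^{-K})$ for every $K$. Since $\eta\ge\ell/2$ is at least a fixed power of $L$, we obtain
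\[
\E U_{t+1}\le\Big(1-\frac a{30\eta_t}\Big)\E U_t+O(L^{-K}).
\]
As $U_0\le L^{o(1)}$ and $\eta_{t+1}=\eta_t-a$, iteration gives
\begin{equation}\label{decay}
\E U_t\le L^{o(1)}(\eta_t/\eta_0)^{1/30}.
\end{equation}

\emph{Step 3: conclusion.} Let $t=T+r$. By \eqref{mean} and \eqref{decay},
\[
\E|c_t-c_0|\le L^{o(1)}\sum_{k<t}\eta_k^{-3/2}(\eta_k/\eta_0)^{1/60}\le L^{o(1)}T^{-1/60}.
\]
If $|x_j(t;u)|\le2\ell$, then $p_j\ge1/(C\ell)$ and so $(\delta_j(t)-c_t)^2\le C\ell U_t$. Furthermore,
\[
\ell\,\E U_t\le L^{o(1)}\,\ell\,(\ell/T)^{1/30}=L^{o(1)}T^{-19/1500}\longrightarrow0 .
\]

At time zero, \eqref{label} gives $p_j/\sum_kp_k=\pi_j(1+O(L^{o(1)}/T))$ for $|j|\le L/2$. The labels with $L/5<|j|\le L/3$ contribute $O(L^{o(1)}T/L)$ to $c_0$. Therefore $c_0=\varphi(\tilde y)-\varphi(y)+o(1)$.

Finally, by the first claim, $|x_j(t;0)|\le\ell$ implies $|x_j(t;u)|\le2\ell$ for all $u$. Integrating $\delta_j(t)$ over $u\in[0,1]$ completes the proof.
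\end{proof}

\subsection{Changing the distant points}

\begin{prop}\label{far}
Let $y$ and $\hat y$ be regular rows with the same $\sigma$, possibly of different lengths, such that $y_j=\hat y_j$ for $|j|\le L/5$. Run both arrays with the same weights. Then, for $t\le2T$,
\[
\max_{|j|\le L/10}|x_j(t)-\hat x_j(t)|\prec L^{-1/10}.
\]
\end{prop}

\begin{proof}
Interlacing gives $y_j\le x_j(t)\le y_{j+t}$. So for $|j|\le L/4$ both $x_j(t)$ and $\hat x_j(t)$ are within $L^{o(1)}T$ of $j$. Set
\[
d=\lfloor L/(20T)\rfloor,\qquad J_t=\{j:|j|\le L/5-td\},\qquad\Delta_t=\max_{j\in J_t}|x_j(t)-\hat x_j(t)| .
\]
Then $\Delta_0=0$.

Fix $k\in J_{t+1}$ and write $x'=x_k(t+1)$ and $\hat x'=\hat x_k(t+1)$. Let $F$ and $\hat F$ be the parts of $G_t$ and $\hat G_t$ coming from labels outside $J_t$. Subtracting the equations $G_t(x')=0$ and $\hat G_t(\hat x')=0$ gives
\[
\sum_{j\in J_t}\gamma_j\frac{(x'-\hat x')-(x_j-\hat x_j)}{(x_j-x')(\hat x_j-\hat x')}=\hat F(\hat x')-F(x').
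\]
All denominators are positive, by interlacing. Let $Z=\sum_{j\in J_t}\gamma_j/((x_j-x')(\hat x_j-\hat x'))$. Keeping only the terms with $|j-k|\le T$ and using \eqref{conc}, we find $1/Z\prec T$. Thus
\begin{equation}\label{farstep}
|x'-\hat x'|\le\Delta_t+O_\prec\big(T\,|F(x')-\hat F(\hat x')|\big).
\end{equation}

Put $\eta=d^{2/3}\asymp L^{3/5}$ and $z=k+\ii\eta$. The points with labels outside $J_t$ lie at distance at least $d/2$ from $k$. On the segment from $x'$ to $z$ we therefore have, by \eqref{ward} and \eqref{LL},
\[
|F'|\le C\sum_j\frac{\gamma_j}{|x_j-k-\ii d|^2}\prec\frac1d .
\]
So $F(x')-F(z)\prec\eta/d$, and the same holds for $\hat F$. By \eqref{LL}, $G_t(z)-\hat G_t(z)\prec\eta^{-1/2}$. The contributions of $J_t$ to $G_t(z)$ and $\hat G_t(z)$ differ by $O_\prec(T/\eta)$, because corresponding points are within $L^{o(1)}T$ of each other. Altogether,
\[
F(x')-\hat F(\hat x')\prec\eta/d+\eta^{-1/2}+T/\eta=O(L^{-3/10}).
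\]
Summing \eqref{farstep} over at most $2T$ steps gives $\Delta_t\prec T^2L^{-3/10}\le L^{-1/10}$. It remains to note that $J_t$ contains all $|j|\le L/10$.
\end{proof}

\begin{prop}\label{compare}
Let $y$ and $\hat y$ be any two labelled regular rows with the same $\sigma$, and run both arrays with the same weights. Then, for $t=T+r$ with $r\ge0$ fixed,
\[
\max_{j:\,\min(|x_j(t)|,|\hat x_j(t)|)\le\ell/2}\big|\hat x_j(t)-x_j(t)-\varphi(\hat y)+\varphi(y)\big|\longrightarrow0\quad\text{in probability.}
\]
\end{prop}

\begin{proof}
Form $\tilde y$ from $y$ by replacing $y_j$ with $\hat y_j$ for $|j|\le L/4$, and then sorting. If two points coincide, move one of them slightly.

By \eqref{label}, sorting affects only labels within $L^{o(1)}$ of $\pm L/4$, and $\|\tilde y-y\|_\infty\le L^{o(1)}$. So $\tilde y$ is regular. It agrees with $\hat y$ for $|j|\le L/5$, which gives $\varphi(\tilde y)=\varphi(\hat y)$, and it agrees with $y$ for $|j|>L/3$.

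Apply Proposition \ref{homog} to $(y,\tilde y)$ and Proposition \ref{far} to $(\tilde y,\hat y)$. Every label in the maximum satisfies $|j|\le L^{o(1)}T$. With high probability it also satisfies $|x_j(t)|\le\ell$, by Proposition \ref{far} and the first claim of Proposition \ref{homog}.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Application to the Hua--Pickrell measures}

Given $\sigma$ as in \eqref{reg}, put $n=\lceil L^2\rceil$ and define $\zeta\in\HH$ by $\bar\zeta=n/\sigma$. Let $\hat y$ be the image of a sample from $\mathfrak m_n$ under $x\mapsto\Re\zeta+x\,\Im\zeta$. Let $\hat x(t)$ be the corners process with top row $\hat y$. By Proposition \ref{HP}, each $\hat x(t)$ is the image of $\mathfrak m_{n-t}$ under the same map.

\begin{lem}\label{ref}
With probability tending to one, $\hat y$ satisfies \eqref{reg} with $L^{\varepsilon_L}=(\log L)^3$. Moreover, $(\hat x(T+r))_{r\ge0}$ converges to $\Bead$.
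\end{lem}

\begin{proof}
By rotation invariance of the circular ensemble, the mean counting measure of $\hat x(t)$ is $n-t$ times the Cauchy law with centre $\Re\zeta$ and scale $\Im\zeta$. Its density is bounded, and tends to one locally uniformly for $t\le T$. Its Stieltjes transform is
\[
\frac{n-t}{\bar\zeta-z}=\sigma+O\Big(\frac{t+|z|}n\Big),\qquad|z|\le2L .
\]
Let $D_t(e)$ be the signed number of points between $0$ and $e$, minus its mean. Integration by parts gives
\[
\hat s_t(z)-\frac{n-t}{\bar\zeta-z}=\int_{\mathbb R}\frac{D_t(e)}{(e-z)^2}\,de .
\]
The first claim now follows from Proposition \ref{known}(iii).

By Proposition \ref{known}(i), $\hat x(T)$ converges to $\Sine$. By Proposition \ref{known}(ii), for fixed $K\ge2$,
\[
\E|\hat s_T(\ii K)-\sigma|\le C\sqrt{\log K}/K+o(1).
\]
So the functions $\hat s_T$ are tight. Any limit in law has a $\Sine$ sample $x$ as its Nevanlinna measure, and tends to $h+\ii\pi$ in probability along the imaginary axis. By Lemma \ref{cont}(i), it equals $h+\operatorname{pv}\sum(x_j-z)^{-1}$. Lemma \ref{cont}(ii) and Skorokhod's representation give the second claim.
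\end{proof}

\begin{prop}\label{meso}
For every regular sequence of top rows, $(x(T+r))_{r\ge0}$ converges to $\Bead$.
\end{prop}

\begin{proof}
Let $y$ be the given top row. Take $\hat y$ as above, independent of the weights. On the event that $\hat y$ is regular, use \eqref{relabel} to label it so that
\[
b_L=\varphi(\hat y)-\varphi(y)\in[-1,1].
\]
Otherwise put $b_L=0$. Note that $b_L$ is independent of the array $x$.

Apply Proposition \ref{compare} conditionally on $\hat y$. On any compact set, the points of $\hat x(T+r)$ and of $x(T+r)+b_L$ then agree up to errors that tend to zero in probability. By Lemma \ref{ref}, the sequence $(x(T+r))_{r\ge0}$ is therefore tight. Pass to a subsequence along which its law converges to some $\mathsf P$ and the law of $b_L$ converges to some $\nu$. Writing $\tau_b$ for translation by $b$, we get
\begin{equation}\label{mixture}
\Bead=\int\tau_b\mathsf P\;\nu(db).
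\end{equation}

Next compare $y$ with the regular row $(y_{j-1}+1)_j$. By \eqref{relabel}, the two phases differ by $o(1)$. In law, the array of the second row is the array of $y$ translated by one. So Proposition \ref{compare} gives $\tau_1\mathsf P=\mathsf P$, and every measure $\tau_b\mathsf P$ in \eqref{mixture} is $\tau_1$-invariant.

On the other hand, $\Bead$ is ergodic under $\tau_1$. Indeed, $\Sine$ is stationary and tail trivial by Proposition \ref{known}(iv), hence mixing. It remains mixing when each point $x_j$ receives the independent mark $(\gamma_j(t))_{t\ge0}$. The bead process is a translation-equivariant function of this marked process.

An ergodic measure is not a nontrivial mixture of invariant measures. So $\tau_b\mathsf P=\Bead$ for $\nu$-almost every $b$. Since $\Bead$ is invariant under all translations, $\mathsf P=\Bead$.
\end{proof}

\subsection{Regularisation of an arbitrary top row}

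\begin{proof}[Proof of Theorem \ref{main}]
For fixed weights, the zeros of \eqref{step} depend continuously on $y$. After a sufficiently small perturbation we may therefore assume that $y^{(n)}$ has distinct points. Then so do all later rows.

Put $L=t_n^{1/2}$, $T=\lfloor L^{1/10}\rfloor$ and $t'=t_n-T$. The functions $m_n(w)=s_0(t_nw)$ converge to $m$ locally uniformly. The map $-1/m$ sends $\HH$ into itself, fixes $\omega$, and is not the identity. By the Schwarz lemma, its derivative at $\omega$ is not $1$. Hence $w\mapsto w+1/m(w)$ has a simple zero at $\omega$.

It follows that, for large $n$, the maps
\[
w\longmapsto w+\frac{t'}{t_n\,m_n(w)}
\]
have uniformly Lipschitz inverses $\omega_n$ on a fixed disc around $0$, with $\omega_n(0)\to\omega$.

Fix $C$ large and let $z\in\HH$ satisfy $|z|\le CL$. Set $z_0=t_n\omega_n(z/t_n)$ and $\sigma(z)=s_0(z_0)$. Then $z_0+t'/\sigma(z)=z$ and $\Im z_0=O(L^2)$. Lemma \ref{locallaw}, applied to this characteristic, gives
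\[
s_{t'}(z)-\sigma(z)\prec1/\Im z\qquad\text{for }\Im z\ge L^\varepsilon .
\]
Moreover $\sigma(z)=\sigma(0)+O(L/t_n)=\sigma(0)+O(1/L)$, and $\sigma(0)\to m(\omega)$. Taking a net of mesh $L^{-2}$ and using $|s'|\le\Im s/\Im z$, we obtain the estimate simultaneously for all such $z$.

Let $\rho_n=\Im\sigma(0)/\pi$, so that $\rho_n\to\rho$. Since $\varepsilon$ is arbitrary, there is a sequence $\varepsilon_L\to0$ such that, with probability tending to one, the row $\rho_nx(t')$ satisfies \eqref{reg} with $\sigma=\sigma(0)/\rho_n$. This $\sigma$ has imaginary part $\pi$ and tends to $h+\ii\pi$.

Condition on this row and apply Proposition \ref{meso} to the remaining steps. We find that $(\rho_nx(t_n+r))_{r\ge0}$ converges to $\Bead$. Replacing $\rho_n$ by $\rho$ does not change the limit.
\end{proof}

\section{On the convergence to equilibrium of the bead chain}\label{secbead}

Najnudel and Vir\'ag \cite{NV1} showed that $\Sine$ is invariant for the bead chain. Theorem \ref{main} places no upper bound on the length of the top row, and this lets us show that $\Sine$ attracts every admissible configuration.

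\begin{thm}\label{ergodic}
Let $\beta>0$ and $h\in\mathbb R$. For every admissible initial configuration, the bead chain satisfies
\[
(x(t+r))_{r\ge0}\longrightarrow\Bead\qquad\text{as }t\to\infty .
\]
Consequently, $\Sine$ is the only invariant law carried by admissible configurations. No translation invariance of the law is assumed.
\end{thm}

\begin{proof}
Let $x$ be the initial configuration, let $s(z)=h+\operatorname{pv}\sum(x_j-z)^{-1}$, and let $t_n\to\infty$. By Lemma \ref{cont}(i) and normality, $s(t_nz)\to h+\ii\pi$ for every $z\in\HH$.

Consider the finite row consisting of the points of $x$ in $[-R,R]$, together with $M$ points at $M/h$ if $h\ne0$. Its Stieltjes transform converges locally uniformly to $s$ as $R,M\to\infty$. Fix $q\ge0$. By Lemma \ref{cont}(ii), for each $n$ we can choose such a row $y^{(n)}$, with at least $2t_n$ points, so that the following two properties hold.
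\begin{itemize}
\item At the points $t_nz$ with $|z|\le n$ and $\Im z\ge1/n$, its Stieltjes transform is within $1/n$ of $s$.
\item The law of its rows $t_n,\dots,t_n+q$ is within $1/n$ of the corresponding law for the bead chain, in a fixed metric for weak convergence.
\end{itemize}
Theorem \ref{main} applies with $m\equiv h+\ii\pi$, $\omega=-1/m$ and $\rho=1$. This proves the convergence.

If the initial configuration is drawn from an invariant law, then $x(t)$ has that law for every $t$. By bounded convergence, $x(t)$ also tends in law to $\Sine$. So the invariant law is $\Sine$.
\end{proof}

\end{document}
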